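\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\vt}{\vartheta}
\newcommand{\lec}{\lesssim}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title[Universal asymptotics for the Faddeev model]{Universal asymptotics for the $2+1$-dimensional equivariant Faddeev model}
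\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of every smooth solution of the $2+1$-dimensional equivariant Faddeev model whose data are constant outside a ball, with no restriction on size or degree. A solution of degree $n$ splits into a free wave and exactly $|n|$ expanding harmonic maps of the same orientation. Their scales are asymptotic to explicit functions of $t$ and $n$, in which no constant depends on the data.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical background and previous results}
Following an idea of Skyrme \cite{S}, Faddeev \cite{F} added a quartic term to the action of the nonlinear $\sigma$ model, in order to keep topologically nontrivial fields from collapsing. For maps ${\bf n}:\R^{2+1}\to\mathbb S^2$, the resulting action is
\begin{equation}\label{act}
S=\int_{\R^{2+1}}\frac12\,\p_\mu{\bf n}\cdot\p^\mu{\bf n}+\frac14\,(\p_\mu{\bf n}\wedge\p_\nu{\bf n})\cdot(\p^\mu{\bf n}\wedge\p^\nu{\bf n}).
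\end{equation}
Lei-Lin-Zhou \cite{LLZ} obtained global solutions for small, smooth, compactly supported data. In the equivariant class, Geba-Nakanishi-Zhang \cite{GNZ} proved global existence and scattering for small degree-$0$ data at the critical regularity. Creek \cite{C} and Geba-Grillakis \cite{GG}, building on work of Li \cite{Li}, then showed that large smooth equivariant solutions are global, without describing them for large times. For the $3+1$-dimensional equivariant Skyrme model, Jeong \cite{J} recently proved that every solution scatters to a static Skyrmion. No such end state is available for \eqref{act}, because dilating a static field lowers its energy.

Without the quartic term one has the energy-critical wave map equation. Its equivariant solutions resolve into harmonic maps and radiation, by Duyckaerts-Kenig-Martel-Merle \cite{DKMM} and Jendrej-Lawrie \cite{JL}. These theorems leave the number, the signs, and the scales of the bubbles undetermined, and many behaviors do occur; see for instance Pillai \cite{P}. Rodriguez \cite{Ro} excluded pure two-bubble solutions. Rapha\"el-Rodnianski \cite{RR} found an open set of collapsing solutions, whose rate was identified by Kim \cite{K} as $2e^{-1}(T-t)e^{-\sqrt{|\log(T-t)|}}$.

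\subsection{Motivation and formulation of the problem}
The quartic term prevents collapse, but there is no soliton to which a large solution could relax. We ask what happens to such a solution. For equivariant maps ${\bf n}(t,r,\omega)=(u(t,r),\omega)$, the Euler-Lagrange equation is
\begin{equation}\label{meq}
\Big(1+\frac{\sin^2u}{r^2}\Big)(u_{tt}-u_{rr})-\Big(1-\frac{\sin^2u}{r^2}\Big)\frac{u_r}{r}+\frac{\sin2u}{2r^2}\,(u_t^2-u_r^2+1)=0,
\end{equation}
and it conserves
\[
E[u]=\frac12\int_0^\infty\Big[\Big(1+\frac{\sin^2u}{r^2}\Big)(u_t^2+u_r^2)+\frac{\sin^2u}{r^2}\Big]\,r\,dr.
\]
We consider data of degree $n\in\mathbb Z$ such that
\begin{equation}\label{data}
u_0/r,\ u_1/r\ \text{are smooth radial functions},\qquad (u_0,u_1)=(n\pi,0)\ \text{ for } r\ge R_0.
\end{equation}
By \cite{GG}, these data have a global solution for which $u/r$ is smooth.

Two simpler objects enter the answer. The first is the harmonic map $Q(r)=2\arctan r$, whose wave map energy is $2$. The second is a \emph{free wave}, that is, a solution of
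\[
\p_t^2u_L-\p_r^2u_L-\frac1r\p_ru_L+\frac{u_L}{r^2}=0
\]
with finite norm
\[
\|(v_0,v_1)\|_{\mathcal E}^2=\int_0^\infty\Big((\p_rv_0)^2+\frac{v_0^2}{r^2}+v_1^2\Big)\,r\,dr.
\]
By the symmetries $u\mapsto-u$ and $t\mapsto-t$, it is enough to treat $n\ge0$ and $t\to+\infty$.

\subsection{Main result}

\begin{thm}\label{main}
Let $u$ solve \eqref{meq} with data \eqref{data} of degree $n\ge0$. For $1\le j\le n$, set
\begin{equation}\label{scales}
\la_1^*(t)=\frac2e\,t\,e^{-\sqrt{\log t}},\qquad \la_j^*(t)=\la_1^*(t)\,\big(3\la_1^*(t)^2\big)^{-\frac{j-1}{2n-1}}.
\end{equation}
Then there is a free wave $u_L$ such that
\begin{equation}\label{res}
\lim_{t\to\infty}\Big\|\Big(u(t)-\sum_{j=1}^nQ\Big(\frac{\cdot}{\la_j^*(t)}\Big)-u_L(t),\ \p_tu(t)-\p_tu_L(t)\Big)\Big\|_{\mathcal E}=0.
\end{equation}
The quartic part of the energy tends to $0$, and $E[u]=2n+\frac12\|(u_L,\p_tu_L)\|_{\mathcal E}^2$.
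\end{thm}

\begin{rem}
For $n=0$ this is scattering without any smallness assumption. For $n\ge1$ the data influence the asymptotic state only through $u_L$. For example, all solutions of degree $2$ have the same two scales, $\la_1^*$ and $(\la_1^*/3)^{1/3}$. The proof uses the condition at infinity in \eqref{data} in an essential way, and we make no claim about general finite-energy data.
\end{rem}

\begin{rem}
The formula for $\la_1^*$ is Kim's collapse rate with $T-t$ replaced by $t$. In \cite{RR,K} that rate governs an open set of wave maps close to $Q$. Here it governs every solution of nonzero degree. Our derivation does not use those papers.
\end{rem}

\subsection{Method of proof}
The substitution of Li \cite{Li} and Creek \cite{C} turns \eqref{meq} into a semilinear equation. In Section 2 we observe that its potential decreases in $r$ to the wave map potential. In the hyperbolic similarity coordinates familiar from the study of self-similar wave maps (see \cite{D}), the equation is then a damped wave equation with a Lyapunov functional. A correction of the type used by Haraux-Jendoubi \cite{HJ} controls the static Euler-Lagrange operator as well. This gives a bubble decomposition at most times, and we never have to differentiate a modulation parameter.

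Section 3 studies the region between a bubble and the cluster of bubbles inside it. There the solution is the sum of a smooth wave and an outgoing wave. The outgoing wave damps the cluster, and a virial identity then balances the force of the outer bubble against the quartic term. Balance is impossible for opposite orientations. For equal orientations it fixes the ratio of the scales. Section 4 deduces that there are exactly $n$ bubbles.

Section 5 treats the outermost scale. A conformal identity and a convexity argument, in the spirit of Levine \cite{Le}, show that the Lyapunov functional cannot converge exponentially fast. An identity for a moment of inertia then yields \eqref{scales}, including the constant.

Throughout, $A\sim B$ means $A/B\to1$, and $A\simeq B$ means $A\lec B\lec A$. Constants may depend on the solution. We translate time so that the data are given at $t_0=R_0+1$. Then $u=n\pi$ for $r\ge t-1$, $t\ge t_0$.

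\section{The analysis for the semilinear equation}

\subsection{Estimating the potential}
Let $B(v,r)=(1+r^{-2}\sin^2v)^{1/2}$ and
\[
\Phi=\int_0^uB\,dv,\qquad N=\int_0^u\sin^2v\,(B^{-1}+B^{-3})\,dv.
\]
We regard $N$ as a function of $(\Phi,r)$ and define
\[
\W(\Phi,r)=\int_0^\Phi\big(z-N(z,r)\big)\,dz,\qquad \V=\W-\tfrac12\sin^2\Phi,\qquad \dot\W=r\p_r\W.
\]
When the wave operator is applied to $\Phi$ and \eqref{meq} is used, all derivatives of $u$ cancel. Since
\[
(r\p_r)^2B=B-B^{-3},\qquad \p_v\frac{\sin v\cos v}{B}=B^{-3}-\sin^2v\,(B^{-1}+B^{-3}),
\]
what remains is
\begin{equation}\label{eq}
r^2\Phi_{tt}-\Phi_{xx}+\W_\Phi=0,\qquad x=\log r.
\end{equation}

\begin{prop}\label{pot}
For $\Phi\ne0$ one has $\V>0$ and $\dot\W<0$. For bounded $\Phi$,
\begin{gather}
|N|\le2r^2|\Phi|,\qquad \dot\W_\Phi^2\lec-\dot\W,\label{p1}\\
|\p_\Phi^j\V|+|\p_\Phi^j\dot\W|\lec|\Phi|^{4-j}\min(1,r^{-2}),\qquad j=0,1,2.\label{p2}
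\end{gather}
As $r\to\infty$, we have $r^2\V\to\V_0(\Phi)$ and $r^2\dot\W\to-2\V_0(\Phi)$ locally uniformly. With $K(x)=Q(e^x)$, the limit satisfies $\int_\R\V_0(K)e^{-2x}dx=4/3$.
\end{prop}

\begin{proof}
By parity we take $\Phi>0$. At fixed $\Phi$,
\[
0<r\p_ru=B^{-1}\int_0^u(B-B^{-1})\,dv\le\Phi,
\]
and the integrand of $N$ increases with $r$. Hence $r\p_rN>0$, and $N$ increases to $\Phi-\sin\Phi\cos\Phi$ as $r\to\infty$. This gives the two signs.

The formula $N_\Phi=\sin^2u\,(B^{-2}+B^{-4})$ gives the first bound in \eqref{p1}, and \eqref{p2} for $r\le1$. For $r\ge1$, \eqref{p2} holds because $N$ is smooth in $(\Phi,r^{-2})\in\R\times[0,1]$ and vanishes to third order at $\Phi=0$. The function $-\dot\W_\Phi$ is nonnegative, Lipschitz in $\Phi$, and zero at $0$. Its square is therefore bounded by a multiple of its primitive, which completes \eqref{p1}.

Expanding in $r^{-2}$, we find $\V_0=4\int_0^\Phi S-S\sin\Phi\cos\Phi$, where $S(\Phi)=\frac12\int_0^\Phi\sin^2$. Since $K'=\sin K=\operatorname{sech}x$, integration by parts gives
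\[
\int\V_0(K)e^{-2x}dx=\frac12\int\operatorname{sech}^4x\;e^{-2x}dx=\frac43.\qedhere
\]
\end{proof}

From now on, \emph{energy} refers to the conserved quantity $\int[\frac12(r^2\Phi_t^2+\Phi_x^2)+\W]\,dx$. It dominates $\int|\sin\Phi||\Phi_x|\,dx$, so $\Phi$ is bounded.

\subsection{Estimating the outgoing derivatives}
Let $\p_\pm=\p_t\pm\p_r$.

\begin{prop}\label{out}
For $t\ge2t_0$, $r\ge1$, and every $j\ge0$, one has $|\p_+^j\Phi|\lec_jr^{-j}$.
\end{prop}

\begin{proof}
For $r\ge t-1$, $\Phi$ is a smooth function of $r^{-2}$ alone. Elsewhere, we use
\begin{equation}\label{transp}
\p_-\p_+(\sqrt r\,\Phi)=r^{-3/2}(\Phi/4-\W_\Phi).
\end{equation}
If the claim holds up to order $j$, then $\p_+^j$ of the right-hand side is $O(r^{-3/2-j})$. Integrating along an incoming ray from $\{r=t-1\}$ gives the claim at order $j+1$.
\end{proof}

\subsection{Static estimates}
We work on $X=(-\infty,b]$ with the measure $dx$. We write $\|\cdot\|$ for the norm of $H^1(X)$ and $\|\cdot\|_2$ for that of $L^2(X)$. Let $\G=(4-\p_x^2)^{-1}$ with the Dirichlet condition at $b$, and let $\|f\|_{-1}^2=\langle f,\G f\rangle$. Put
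\[
E_0(w)=\frac12\int_X(w_x^2+\sin^2w),\qquad E_0'(w)=-w_{xx}+\sin w\cos w.
\]
For $b>x_1>\dots>x_m$, we set
\[
K_j=K(\cdot-x_j),\qquad \K=\sum_jK_j,\qquad \rho=\sum_{j<m}e^{x_{j+1}-x_j},\qquad \mu=e^{x_1-b}.
\]
The first two parts of the next statement are standard; compare \cite{JL}.

\begin{prop}\label{stat}
i) Suppose that $w(-\infty)=0$, $w(b)\to m\pi$, and $E_0(w)\le2m+o(1)$ along a sequence. Then $w=\K+g$, where $\rho+\mu+\|g\|\to0$ and $\langle g,K_j'\rangle=0$.

ii) For such a decomposition,
\begin{gather}
E_0(w)=2m+(8+o(1))\rho+q+O(\mu^2),\qquad q\simeq\|g\|^2,\label{s1}\\
\|E_0'(w)\|_{-1}\lec\|g\|+\rho,\qquad \|g\|\lec\|E_0'(w)\|_{-1}+|g(b)|+\rho.\label{s2}
\end{gather}

iii) Let $r=r(x)\gtrsim\la e^{x-x_m}$, with $r\sim\la e^{x-x_m}$ for bounded $x-x_m$. Let $\Phi=\K+g$ with $\rho+\mu+\|g\|\to0$. If $\int_X\V\to0$, then $\la\to\infty$. If $\la\to\infty$, then
\begin{equation}\label{s3}
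\begin{gathered}
\int_X\V=\frac{4+o(1)}{3\la^2}+O(\|g\|^4),\qquad -\int_X\dot\W=\frac{8+o(1)}{3\la^2}+O(\|g\|^4),\\
\|\V_\Phi\|_2\lec\la^{-2}+\|g\|^3,
\end{gathered}
\end{equation}
and both integrals are $\gtrsim\la^{-2}$.
\end{prop}

\begin{proof}
The Bogomol'nyi identity $E_0(w)=\frac12\|w_x-|\sin w|\|_2^2+\int_0^{w(b)}|\sin|$ shows that $w_x-|\sin w|\to0$ in $L^2$. Near a point where $w=(j-\frac12)\pi$, the function $w$ thus converges in $H^1_{loc}$ to $(j-1)\pi+K$. These $m$ kinks exhaust the energy. Minimizing $\|w-\K\|_2$ over the $x_j$ gives i).

The operator $-\p_x^2+\cos2K$ has the positive zero mode $K'$ and essential spectrum $[1,\infty)$. A slowly varying partition of unity then gives
\begin{equation}\label{coer}
\|v\|^2\lec\int_X(v_x^2+v^2\cos2\K)+C\sum_j\langle v,K_j'\rangle^2,\qquad v\in H^1(X).
\end{equation}
The tails $K\sim2e^x$ and $\pi-K\sim2e^{-x}$ give $\|E_0'(\K)\|_2\lec\rho$ and $E_0(\K)=2m+(8+o(1))\rho+O(\mu^2)$. Part ii) follows from Taylor's formula, and from testing $E_0'(w)$ against $g-g(b)e^{x-b}$.

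The first assertion of iii) and the lower bounds come from Proposition \ref{pot} on $|x-x_m|\le1$. For \eqref{s3}, we use dominated convergence on $x\ge x_m-C$. On $x\le x_m-C$, we use \eqref{p2} and $|\Phi|\lec e^{x-x_m}+|g|$. Then we let $C\to\infty$.
\end{proof}

We will use two weights: $r=e^x$, and $\Om=1/|\sinh x|$ when $b=0$. The kernel of $\G$ is bounded by $C\min(1,b-x)e^{-2|x-x'|}$, and $\G(4-\p_x^2)v=v-v(b)e^{2(x-b)}$. Hence, for any bounded function $V$,
\begin{align}
\|r\,\G(-\p_x^2+V)v\|_2&\lec\|rv\|_2+e^b|v(b)|,\label{g1}\\
\|\Om\,\G(-\p_x^2+V)v\|_2&\lec\|\Om v\|_2,\qquad \|\Om v\|_{L^1\cap L^2}\lec\|v\|\qquad(v\in H^1_0).\label{g2}
\end{align}
The last bound is Hardy's inequality.

\section{Estimating the inner scales}

This section proves the following local statement.

\begin{prop}\label{neck}
Let $m\ge1$, $\iota=\pm1$, and $t_k,L_k\to\infty$ with $L_k/t_k\to0$. Assume that
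\begin{enumerate}
\item[(a)] $\Phi(t_k+L_kt,L_kr)\to m\pi+\iota Q(r)$ locally uniformly on $[-1,1]\times(0,1]$;
\item[(b)] the energy in $\{r\le L_k\}$ is at most $2m+1+o(1)$, uniformly for $|t-t_k|\le L_k$.
\end{enumerate}
Then $\iota=1$. Moreover, the radii $\la_1\gg\dots\gg\la_m$ of the $m$ inner bubbles at time $t_k$ satisfy, with $\la_0=L_k$,
\begin{equation}\label{equil}
\frac{\la_{j+1}}{\la_j}\sim\frac1{3\la_m^2},\qquad0\le j<m.
\end{equation}
\end{prop}

\subsection{Preliminary reductions}
We use the rescaled variables of (a) and drop the index $k$. Thus $\W$ is evaluated at $Lr$, while the $\la_j$ remain unscaled radii.

The energy of $Q$ on $(0,1)$ is $1$. By (a), (b), and Proposition \ref{stat}, uniformly for $|t|\le1$,
\begin{equation}\label{soft}
\Phi=\sum_{j=1}^mQ\Big(\frac{Lr}{\la_j(t)}\Big)+\iota Q(r)+o(1)\ \text{ in }H^1(x\le0),\qquad \|r\Phi_t\|_{L^2(x\le0)}\to0,
\end{equation}
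and $\la_m(t)\to\infty$. Define
\[
y=\la_1/L\to0,\qquad \Pi=8\,(3L^2y^2)^{-\frac1{2m-1}}\to0.
\]
We argue by induction on $m$. If $m\ge2$, then \eqref{soft} shows that (a) and (b) hold at every $|t|\le1/2$ with $m-1$ in place of $m$ and $\la_1(t)$ in place of $L$. Hence, for every $m\ge1$ and uniformly in $|t|\le1/2$,
\begin{equation}\label{ind}
8\la_{j+1}/\la_j\sim\Pi\quad(1\le j<m),\qquad \tfrac83\la_m^{-2}\sim\Pi.
\end{equation}
The function $F(y)=(m-\frac12)\Pi+8y$ has its only minimum at the point $y_*$ where $\Pi=8y$. We have to show that $\iota=1$ and $y(0)\sim y_*$.

It is enough to prove this, after a time translation of size $o(1)$, under the extra assumption that for some $\e\to0$
\begin{equation}\label{pick}
y(t)\lec\e+|t|^{5/2}\quad(|t|\le1/2),\qquad y(0)+\Pi(0)\gtrsim\e.
\end{equation}
Indeed, choose $t_*$ at which $y^{2/5}-|t|$ is at least half of its supremum, and put $\e=y(t_*)$. Then $|t_*|\le\e^{2/5}$, and \eqref{pick} holds around $t_*$. So $\iota=1$ and $\e\sim y_*$. Since $y+\Pi\gtrsim y_*$ at all times, \eqref{pick} then also holds around $0$.

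We assume \eqref{pick} and set
\[
\e=\de^{30},\qquad \ell=\de^{12}=\e^{2/5},\qquad R=\de^{13},\qquad \La=\log(1/\e).
\]

\subsection{The smooth part and the outgoing part}
Let $\phi=\Phi-m\pi$ and $f_0(\phi)=\phi-\sin\phi\cos\phi$. Then
\begin{equation}\label{lin}
r^2\phi_{tt}-\phi_{xx}+\phi=f:=f_0(\phi)-\V_\Phi,\qquad |\V_\Phi|\lec\min(1,y/r)^2.
\end{equation}
The retarded solution operator of the left-hand side is
\[
G*f=\iint G(t-t';r,r')f(t',r')\,dt'\frac{dr'}{r'}.
\]
Its kernel has Laplace transform $I_1(\zeta r_<)K_1(\zeta r_>)$. Here $r_<=\min(r,r')$, $r_>=\max(r,r')$, and, in this section, $I_1$ and $K_1$ are the modified Bessel functions. Equivalently,
\begin{equation}\label{ker}
G(\tau)=\frac1\pi\int_0^\pi k(\tau+r_<\cos\alpha)\cos\alpha\,d\alpha,\qquad k(\tau)=\frac{\tau\,{\bf1}_{\tau>r_>}}{r_>\sqrt{\tau^2-r_>^2}}.
\end{equation}
It follows that
\begin{equation}\label{kb}
\int|G|\,d\tau\lec(r_</r_>)^{1/2},\qquad |G|\lec rr'\tau^{-3}\quad\text{for }\tau\ge4r_>.
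\end{equation}
For $\tau\ge4r_>$, the function $G/(rr')$ is smooth in $(\tau,r^2,r'^2)$.

\begin{prop}\label{dec}
On $\{|t|\le\ell,\ r\le R\}$ we can write $\phi=U+\psi$, where $U$ solves \eqref{lin} with zero right-hand side, $U(t,0)=0$, and
\begin{equation}\label{Ub}
|U_r-c|\lec\ell^{1/3},\qquad |U_{tr}|\lec\ell^{-2/3},\qquad \phi^2+\psi^2\lec\min(1,\e/r)
\end{equation}
for a constant $c\to2\iota$. At $r=R$, let
\[
Z=R\psi_t+\psi_x+\psi/2,\qquad \cB^2=R^2\psi_t^2+\psi_x^2+\psi^2.
\]
Then, for every interval $\mathcal J\subset[-\ell,\ell]$ of length at least $2R$,
\begin{equation}\label{som}
\int_{\mathcal J}Z^2dt\lec\de^{46},\qquad \int_{\mathcal J}\cB^2dt\lec R^2\int_{\mathcal J}\psi_t(t,R)^2dt+\de^{46}.
\end{equation}
\end{prop}

\begin{proof}
Let $\chi$ be a smooth cutoff, equal to $1$ on $[-20,20]$ and supported in $[-40,40]$. For $\ell\le a\le a_0=1/100$, put
\[
\chi_a=\chi(t/a)\chi(r/a),\qquad \Box_a=\{|t|\le a,\ r\le a\},\qquad U^a=\phi-G*(\chi_af).
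\]

\emph{Step 1: $U^a$ is smooth and odd in $r$ on $\Box_a$, with $|\p^jU^a|\lec_ja^{-j}$.} We rescale to $a=1$. On $\Box_1$, $U^a$ is the retarded field of the commutator of the operator in \eqref{lin} with $\chi_1$, applied to $\phi$. The part of this source in $\{r'\le3\}$ lies in $\{|t'|\ge20\}$, where the kernel is smooth, so we can integrate by parts.

In $\{r'\ge2\}$ we write $\phi_r=\p_+\phi-\phi_t$. By Proposition \ref{out}, which applies because $\ell L\to\infty$, the source is $h_1+\p_th_2$ with all $\p_+^jh_i$ bounded. By \eqref{ker},
\[
G*h_i=\frac1\pi\int_0^\pi A_i(t+r\cos\alpha)\cos\alpha\,d\alpha,\quad A_i(t)=\iint_{\eta>0} h_i(t-r'\cosh\eta,r')\cosh\eta\,d\eta\,\frac{dr'}{r'}.
\]
On the last integrand, $\p_t=(1+\cosh\eta)^{-1}(\p_+-d/dr')$. Repeated integration by parts shows that $A_i$ is smooth.

\emph{Step 2: a pointwise bound.} Let $\theta=17/36$ and
\[
\varpi=r^\theta+\min\Big(1,\frac{\e+|t|^{5/2}}r\Big)^\theta.
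\]
We have $\varpi(t',r')\lec\varpi(t,r')+(|t-t'|^2/r')^\theta$ and $\theta<1/2$. So \eqref{kb} gives $|G|*(\chi_{a_0}\varpi)\lec\varpi$. By \eqref{soft}, $\phi$ is small where $\varpi$ is small, and $\varpi\gtrsim1$ outside $\Box_{a_0}$. Let $A=\sup_{\Box_{a_0}}|\phi|/\varpi<\infty$. For any $\eta>0$ and large $k$, we get $|f|\le(\eta A+C_\eta)\varpi$. Together with Step 1, this gives $A\lec1$. Thus $|\phi|\lec\varpi$ and $|f|\lec\varpi^3$.

\emph{Step 3: the smooth part.} Let $a\le a'\le2a$. By \eqref{kb}, and since $1<3\theta<3/2$, we have $|U^a-U^{a'}|\lec a^{3\theta}$ on $\Box_a$. Since $3\theta>4/3$, interpolation with Step 1 gives
\[
|\p^j(U^a-U^{a'})|\lec a^{4/3-j},\qquad j\le2.
\]
Put $U=U^\ell$ and $c=U_r(0,0)$. Summing over dyadic $a$ gives the bounds on $U$, and also $|c-U^a_r(0,0)|\lec a^{1/3}$. For fixed $a$, assumption (a) shows that the limit of $U^a$ is $2\iota r+O(a^3)$ on $\Box_a$. Interpolating again and letting $a\to0$, we obtain $c\to2\iota$.

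\emph{Step 4: the outgoing part.} We have $\psi=G*(\chi_\ell f)$ and $|\chi_\ell f|\lec r^{3\theta}+\min(1,\e/r)^{3\theta}$. The last bound in \eqref{Ub} follows from \eqref{kb}. For imaginary $\zeta$, the classical asymptotics give
\begin{equation}\label{bes}
\begin{gathered}
(1+|\zeta|)|I_1|+|\zeta I_1'|\lec\min(|\zeta|,|\zeta|^{1/2}),\\
|K_1|\lec|\zeta|^{-1}+|\zeta|^{-1/2},\qquad |\zeta K_1'+(\zeta+\tfrac12)K_1|\lec|\zeta|^{-1}.
\end{gathered}
\end{equation}
Let $\bar\psi(t)$ be the average of $\psi(\cdot,R)$ over $[t-R,t]$. By \eqref{bes}, the Fourier multipliers taking $(\chi_\ell f)(\cdot,r')$ to $Z$ and to $\bar\psi$ are $O(\min(1,r'/R))$. Hence
\[
\|Z\|_{L^2_t}+\|\bar\psi\|_{L^2_t}\lec\sqrt\ell\,(\e/R+\ell^{3\theta})\lec\de^{23}.
\]
This and Poincar\'e's inequality give \eqref{som}.
\end{proof}

\subsection{Energy and virial estimates}
We apply Proposition \ref{stat} to $w=\Phi-U=m\pi+\psi$ on $x\le b=\log R$, and write $w=\K+g$. The new scales agree with the old ones up to factors $1+o(1)$, and we use them from now on. Note that $y\lec\e$ and $\mu=y/R\lec\de^{17}$ for $|t|\le\ell$. Put
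\[
D=\|r\psi_t\|_2^2+\|g\|^2+\Pi=o(1).
\]
We have $\int_0^\infty f_0(Q(r/y)-\pi)\,dr=-4y$. Comparing $\phi$ with $Q(r/y)-\pi$, and using \eqref{p2}, \eqref{ind}, and \eqref{Ub}, we find
\begin{equation}\label{dip}
\int_0^Rf\,dr=-4y+O(\e\La\sqrt D+\de^{34})=-4y+o(D)+O(\de^{34}).
\end{equation}
The same holds for $f_0(\phi)$, and $\int_0^R|f|\,dr\lec\e$.

First, we consider the energy. Let $\mathcal N=\phi^2/2-\W$, so that $\mathcal N_\Phi=f$, and define
\[
\cH=\int_{-\infty}^b\Big[\tfrac12(r^2\psi_t^2+\psi_x^2+\psi^2)-\mathcal N\Big]dx-2m+\tfrac14\psi(t,R)^2.
\]
We have $\psi^2/2-\mathcal N=\frac12\sin^2w+\V-Uf_0(\phi)+O(U^2(\phi^2+\psi^2))$. By \eqref{s1}, \eqref{s3}, \eqref{ind}, and \eqref{dip},
\begin{equation}\label{Hexp}
\cH=q+(m-\tfrac12+o(1))\Pi+4cy+O(\de^{34}),\qquad q\simeq\|r\psi_t\|_2^2+\|g\|^2.
\end{equation}
Since $\psi$ solves \eqref{lin} with the same $f$,
\[
\cH'=(\psi_tZ-R\psi_t^2)\big|_{r=R}-\int fU_t\,dx.
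\]
So \eqref{Ub} and \eqref{som} give, for $-\ell\le t_1\le t_2\le\ell$,
\begin{equation}\label{en}
\cH(t_2)+\frac R2\int_{t_1}^{t_2}\psi_t(t,R)^2dt\le\cH(t_1)+C\de^{33}.
\end{equation}

Secondly, we multiply by $\psi_x$ and integrate over $r\le R'$, where $R'\le R$. The boundary terms at $r=0$ cancel, and we get the virial identity
\begin{equation}\label{vir0}
\begin{split}
\frac d{dt}\int r^2\psi_t\psi_x\,dx&+\int\big(r^2\psi_t^2-\dot\W+fU_x\big)dx\\
&=\Big[\tfrac12(r^2\psi_t^2+\psi_x^2-\psi^2)+\mathcal N\Big]_{r=R'}.
\end{split}
\end{equation}
For $R'=R$, it takes the form
\begin{equation}\label{vir}
\mathfrak p'+\|r\psi_t\|_2^2+\Pi-4cy=O(\cB^2+\de^{34})+o(D),\qquad |\mathfrak p|\lec RD+\de^{46}.
\end{equation}

Finally, we control $g$. We have $r^2w_{tt}+E_0'(w)=f-f_0(\psi)$, and the square of the $L^2$ norm of the right-hand side is $o(D)+O(\de^{34})$. We differentiate $\langle r^2w_t,\G E_0'(w)\rangle=O(RD)$ and apply \eqref{g1} and \eqref{s2}. This gives
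\begin{equation}\label{gest}
\int_{t_1}^{t_2}\|g\|^2\lec\int_{t_1}^{t_2}\big(\|r\psi_t\|_2^2+\cB^2+o(D)\big)+R\big(D(t_1)+D(t_2)\big)+\de^{46}.
\end{equation}

Combining \eqref{som}, \eqref{en}, \eqref{vir}, and \eqref{gest}, we obtain for $\ell/2\le T\le\ell$
\[
\int_{-T}^T(D+y)\lec R\sum_\pm(D+y)(\pm T)+\sigma,\qquad \sigma=\begin{cases}\de^{46}&\text{if }\iota=-1,\\ \e\ell&\text{if }\iota=1.\end{cases}
\]
Averaging in $T$ over an interval of length $\ell/100$ gains a factor $R/\ell=\de$. After $34$ such steps,
\begin{equation}\label{avg}
\int_{-\ell/2}^{\ell/2}(D+y)\,dt\lec\sigma.
\end{equation}
We pick $t_1\in[-\ell/2,-\ell/4]$ with $(D+y)(t_1)\lec\sigma/\ell$. Then \eqref{Hexp} and \eqref{en} give
\begin{equation}\label{sup}
D\lec y+\sigma/\ell+\de^{33}\lec\e\quad\text{on }[-\ell/4,\ell],\qquad \int_{-\ell/4}^\ell\cB^2dt\lec\de\e\ell.
\end{equation}

\subsection{Excluding opposite orientations}
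Suppose that $\iota=-1$. Then \eqref{sup} and \eqref{pick} give $y(0)\simeq\e$. Also,
\[
\|w(t)-w(0)\|_{L^2(r\simeq\e)}\lec|t|/\sqrt\e,
\]
so $y(t)\simeq\e$ for $|t|\ll\sqrt\e$. Hence $\int_{-\ell/2}^{\ell/2} y\,dt\gtrsim\e^{3/2}=\de^{45}$, which contradicts \eqref{avg}. Therefore $\iota=1$.

\subsection{Estimating the kinetic energy}
Let $\mathcal I=[-\ell/8,0]$. We claim that
\begin{equation}\label{kin}
\int_{\mathcal I}\big(\|r\psi_t\|_2^2+|\Pi-8y|\big)dt=o(\e\ell).
\end{equation}
Since $\|rU_t\|_2^2\lec\de^{36}$, we may use $\Phi_t$ and $\psi_t$ interchangeably here.

The function $v=\Phi_t$ solves $r^2v_{tt}-v_{xx}+v=N_\Phi v$. We solve this equation inward, starting from $r=R$. The propagator from $r'$ to $r<r'$ is the multiplier
\[
S=I_1(\zeta r')K_1(\zeta r)-K_1(\zeta r')I_1(\zeta r),\qquad \zeta\in i\R,
\]
whose kernel is supported in $|t|\le r'-r$. By \eqref{bes}, $(1+|\zeta|r')|S|+|r'\p_{r'}S|\lec r'/r$. Write $\mathcal I_r=\mathcal I+[-r,r]$. Duhamel's formula, \eqref{Ub}, and \eqref{sup} yield
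\begin{equation}\label{side}
r\|v(\cdot,r)\|_{L^2(\mathcal I_r)}\lec(\de\e\ell)^{1/2}+\int_r^Rr'\|N_\Phi v(\cdot,r')\|_{L^2(\mathcal I_{r'})}\frac{dr'}{r'}.
\end{equation}
Let $v^\flat$ be given by the same Duhamel formula, with the source restricted to $r'\ge\e/\La$. Thus $v^\flat=v$ for $r\ge\e/\La$. As $N_\Phi\lec\min(1,\e/r)$, Gronwall's inequality gives $r^2\|v^\flat(\cdot,r)\|^2_{L^2(\mathcal I)}\lec\La^C\de\e\ell$ for every $r\le R$.

We split $\mathcal I$ into intervals $\mathcal J$ of length $T\simeq\La^3\sqrt\e$. All but a fraction $o(1)$ of them satisfy
\begin{equation}\label{good}
\int_{\mathcal J}\int_{b-2\La^2}^br^2|v^\flat|^2dx\,dt\le\de^{1/2}\e T.
\end{equation}
By \eqref{sup}, the other intervals are negligible in \eqref{kin}. So let $\mathcal J$ satisfy \eqref{good}. For $t,t'\in\mathcal J$,
\[
\|\Phi(t)-\Phi(t')\|_{L^2(\e/\La\le r\le R)}\lec\La^4\de^{1/4}\to0.
\]
Along a subsequence, $y/\e$ therefore converges to a constant $y_0\ge0$, uniformly on $\mathcal J$.

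Next, we average \eqref{vir0} with respect to $\log R'$ over $\La\sqrt\e\le R'\le\La^2\sqrt\e$. The right-hand side becomes $O(\e/\log\La)$. The differentiated quantity is $O(\La^2\e^{3/2})=o(\e T)$. The kinetic energy in $r\ge R'$ is controlled by \eqref{good}. Hence
\begin{equation}\label{short}
\int_{\mathcal J}\big(\|r\psi_t\|_2^2+\Pi-8y\big)dt=o(\e T).
\end{equation}
If $y_0=0$, this shows that $\mathcal J$ contributes $o(\e T)$ to \eqref{kin}.

Let $y_0>0$. By \eqref{ind}, $\Pi$ and all the scales are constant on $\mathcal J$ up to factors $1+o(1)$. In view of \eqref{short}, it remains to show that $\int_{\mathcal J}\|rv\|_2^2\,dt=o(\e T)$. Since $N_\Phi=2\sin^2\Phi-\V_{\Phi\Phi}$ and $\|g\|^2\lec\e$,
\[
\int_{b-2\La^2}^b\sup_{t\in\mathcal J}N_\Phi\,dx\lec1.
\]
We apply the Volterra estimate behind \eqref{side} to $v-v^\flat$, on the interval $\mathcal J$ shortened by $\e/\La$ at each end. The removed ends are negligible by \eqref{sup}. Gronwall's inequality and \eqref{good} then give
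\[
\int_{\mathcal J}\int_{b-2\La^2}^br^2v^2dx\,dt=o(\e T).
\]
For smaller radii we use the virial identity for \eqref{eq}, which implies
\[
\frac d{dt}\int_{-\infty}^{b'}r^2\Phi_t\Phi_x\,dx+\int_{-\infty}^{b'}r^2\Phi_t^2dx\le\tfrac12\big(r^2\Phi_t^2+\Phi_x^2\big)\big|_{x=b'}.
\]
We average $b'$ over a subinterval of $[b-2\La^2,b-\La^2]$ whose length, and whose distance from every $x_j$, are $\gtrsim\La^2$. The right-hand side becomes $O(\e/\La^2)$, and the differentiated quantity is $O(e^{-\La^2})$. This proves \eqref{kin}.

By \eqref{kin}, \eqref{gest}, and \eqref{sup}, there is a time $t_1\in\mathcal I$ at which $q=o(\e)$ and $\Pi=8y+o(\e)$. The second relation gives $F(y(t_1))\le F(y_*)+o(\e)$. By \eqref{Hexp} and \eqref{en},
\[
\e\lec F(y(0))\le\cH(0)+o(\e)\le\cH(t_1)+o(\e)\le F(y_*)+o(\e).
\]
The quotient $F(y)/F(y_*)$ is a fixed function of $y/y_*$, with a strict minimum at $1$ and infinite limits at $0$ and $\infty$. So $y(0)\sim y_*$, and Proposition \ref{neck} is proved. \qed

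\section{Estimating the energy inside the light cone}

\subsection{The Lyapunov functional and its properties}
From now on, we use the coordinates
\[
t=e^s\cosh\eta,\qquad r=e^s\sinh\eta,\qquad x=\log\tanh(\eta/2)\in(-\infty,0).
\]
We put $\Om=\sinh\eta=1/|\sinh x|$ and $\Ga=\cosh\eta$, so that $\Om_x=\Om\Ga$ and $\Ga_x=\Om^2$. Equation \eqref{eq} becomes
\[
\Om^2(\Phi_{ss}+\Phi_s)+\Theta=0,\qquad \Theta:=-\Phi_{xx}+\W_\Phi.
\]
We write $\phi=\Phi-n\pi$, $a=\Om\Phi_s$, and
\[
\mathfrak e=\tfrac12(a^2+\Phi_x^2)+\W,\qquad \mathfrak d=a^2-\dot\W\ge0.
\]
Direct computation gives
\begin{equation}\label{cons}
\p_s\mathfrak e=\p_x(\Phi_s\Phi_x)-\mathfrak d,\qquad (\p_s+1)(\Om a\Phi_x)=\p_x(\mathfrak e-2\W)-\Ga\mathfrak d.
\end{equation}
For fixed large $s$ and $x$ near $0$, we are in the region $r\ge t-1$, where $\phi$ and $\W$ are $O(r^{-2})$. For this reason all integrals below converge, and no boundary terms appear at $x=0$. In particular,
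\[
H=\int\mathfrak e\,dx\qquad\text{satisfies}\qquad H'=-\D,\quad \D:=\int\mathfrak d\,dx.
\]
Let $\vt=\|\Theta\|_{-1}$ and $\cP=\langle\Om a,\G\Theta\rangle$. Then
\begin{equation}\label{HJ}
\cP'+\cP+\vt^2=\langle a,\Om\G\Theta_s\rangle,\qquad \Theta_s=(-\p_x^2+\W_{\Phi\Phi})\Phi_s+\dot\W_\Phi.
\end{equation}
By \eqref{g2} and \eqref{p1}, the right-hand side is $O(\D)$, and $|\cP|\lec\|a\|_2\vt$. Moreover, $\vt$ is bounded, because $\W_\Phi^2\lec\W$. Therefore
\begin{equation}\label{diss}
\int_s^\infty(\D+\vt^2)\lec H(s)-H(\infty)+|\cP(s)|.
\end{equation}

\subsection{Counting the bubbles}

\begin{prop}\label{count}
One has $H(s)\to2n$. If $n\ge1$, then $\Phi(s)=\K+g$ as in Proposition \ref{stat}, with $m=n$ and $b=0$. The radii $\la_j=e^s\Om(x_j)$ tend to infinity and satisfy
\begin{equation}\label{chain}
\la_{j+1}/\la_j\sim1/(3\la_n^2),\qquad1\le j<n.
\end{equation}
\end{prop}

\begin{proof}
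By \eqref{diss} and the maximal inequality, there are $s_k\to\infty$ with
\begin{equation}\label{max}
(\D+\vt^2)(s_k)+\sup_{0<\sigma<1}\frac1\sigma\int_{|s-s_k|<\sigma}\D\,ds\to0.
\end{equation}
Any sequence of translates of $\Phi(s_k)$ subconverges in $H^1_{loc}$ to a bounded, finite-energy static solution of a limiting equation. There are four cases.
\begin{itemize}
\item If $r\to0$, the equation is $\Phi_{xx}=\Phi$, so the limit is $0$.
\item If $r\simeq1$, the limit is $0$ because $\D(s_k)\to0$.
\item If $r\to\infty$ and $x\to-\infty$, the limit is a multiple of $\pi$, or such a multiple plus or minus a translate of $K$.
\item If $x$ stays bounded, then $\Phi_x^2=\sin^2\Phi$ and $\Phi(0)=n\pi$, so the limit is $n\pi$.
\end{itemize}
Along a subsequence, we thus find finitely many separated kinks and antikinks. Away from them, $\Phi$ is uniformly close to a multiple $i\pi$, with $i=0$ to the left of the first one. In these regions, $(\Phi-i\pi)\W_\Phi\ge\frac12(\Phi-i\pi)^2-C|i|r^{-2}$. Testing $\Theta$ against a cutoff of $\Phi-i\pi$ shows that they carry no energy in the limit. So $H(s_k)$ tends to twice the number of bubbles.

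Suppose that the orientations are not all equal. Up to the sign of $\Phi$, the innermost $m\ge1$ bubbles are increasing, and the next one, of radius $L_k$, is decreasing. Let $t_k=e^{s_k}$. On the scale $L_k\ll t_k$, the hyperboloid $s=s_k$ converges to the slice $t=t_k$. We have $r\Phi_t=\Ga a-\Om\Phi_x$. So \eqref{max} shows that the rescaled $\Phi_t$ tends to $0$ in $L^2_{loc}(\R\times(0,\infty))$. With the equicontinuity given by the energy, this proves (a) of Proposition \ref{neck}, with $\iota=-1$.

The energy flux through the hyperboloid has density $\Ga\mathfrak e-\Om a\Phi_x$. The flux through $r=\beta L_k$ during $|t-t_k|\le L_k$ tends to $0$ on average in $\beta$. Taking $\beta$ slightly larger than $1$ proves (b). This contradicts Proposition \ref{neck}.

All orientations are therefore equal, there are exactly $n$ bubbles, and $H\to2n$ by monotonicity. Proposition \ref{stat} now applies for all large $s$, and $\|a\|_2^2+\int\V\to0$. In particular,
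\begin{equation}\label{locconv}
\Phi(e^s+\la_jt,\la_jr)\to(n-j)\pi+Q(r)\qquad\text{locally uniformly for }r>0.
\end{equation}
If $n\ge2$, then (a) and (b) hold along every sequence of times, with $m=n-1$ and $L=\la_1$. This gives \eqref{chain}.
\end{proof}

\section{Estimating the outer scale}

In the next two subsections, $n\ge1$. We set
\[
h=H-2n,\qquad \mu=e^{x_1},\qquad M=\log(1/\mu),\qquad \omega=\la_n^{-2}.
\]
Then $\la_1\sim2e^s\mu$, and $\rho\lec\omega\lec\min(h,\D)$ by \eqref{chain} and Proposition \ref{stat}. We correct $\K$ so that it meets the boundary condition:
\[
\Xi=\K+(n\pi-\K(0))e^x,\qquad g_1=\Phi-\Xi\in H^1_0.
\]
Here $n\pi-\K(0)=2\mu+O(\mu^3+\mu\rho)$. Expanding around $\K$, we find
\[
E_0(\Xi)=2n+4\mu^2+O(\mu^3+\omega),\qquad \|E_0'(\Xi)\|_2\lec\mu^2+\omega,\qquad |\langle g_1,K_j'\rangle|\lec\mu^2M.
\]
By \eqref{coer} and \eqref{s3}, it follows that
\begin{equation}\label{g1b}
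\|g_1\|\lec\vt+\mu^{3/2}+\omega,\qquad \mu^2+\|g\|^2+\vt^2+\D\lec h.
\end{equation}
With $\mathfrak r=\vt^2+\omega+\mu^{5/2}$, the same expansion and \eqref{diss} give
\begin{equation}\label{A}
h=4\mu^2+\tfrac12\|a\|_2^2+O(\mathfrak r),\qquad \int_s^\infty(\D+\vt^2+\omega)\lec h(s).
\end{equation}

\subsection{The conformal estimate}

\begin{prop}\label{noexp}
There is no $c>0$ for which $h\lec e^{-cs}$.
\end{prop}

\begin{proof}
Let $A=a+\Om\phi$. The conformal energy and its coercive version are
\[
\cC=\int\Big[\tfrac12\Ga(A^2+\Phi_x^2)+\Om A\Phi_x+\Ga\W\Big]dx-2n,\qquad \F=\cC+C_0\mu^2M.
\]
The integrand is at least $\Ga\W$. It is also at least $\frac14A^2+\frac12\Phi_x^2+\W-\Om^2\Phi_x^2$. We use the second bound and \eqref{coer} on $x\le-x_0$, and the first bound on $x\ge-x_0$. For large constants $x_0$ and $C_0$, we get
\begin{equation}\label{Fco}
\F\gtrsim\mu^2M+\omega+\int_{x\le-x_0}(a^2+g_x^2+g^2)+\int_{x\ge-x_0}\Ga\phi^2.
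\end{equation}
In particular, $\F\gtrsim\mu^2+(e^s\mu)^{-2}\gtrsim e^{-s}$. This lower bound is where the quartic term enters.

For a large parameter $\La$, let $\chi$ be a cutoff equal to $1$ on $x\le-2\La$ and to $0$ on $x\ge-\La$, with $|\chi'|+|\chi''|\lec1/\La$. Put $\xi=1-\chi(\cdot+\La)$, $\D_\chi=\int\chi\Ga\mathfrak d$, and
\[
\cC_\La=\int\Big[\Ga\mathfrak e+\Om a\Phi_x+\xi\Ga\Om^2\big(\phi\phi_s-\tfrac12\phi^2\big)\Big]dx-2n.
\]
With $\xi$ replaced by $1$, this expression equals $\cC$. So $|\cC_\La-\cC|\lec\mu\sqrt{M\F}+e^{-\La}\F$. By \eqref{cons} and the equation,
\begin{align*}
\cC_\La'+2\cC_\La={}&\int(1-\xi)\Ga(\Phi_x^2-a^2+2\W)-4n+2\int\Ga\dot\W\\
&+\int\xi\Ga(2\W-\phi\W_\Phi)+\int\big(\tfrac12\xi''\Ga+\xi'\Om^2\big)\phi^2.
\end{align*}
Since $2\W-\phi\W_\Phi=O(\phi^4+r^{-2})$, we obtain
\begin{equation}\label{conf}
\cC_\La'+2\cC_\La\lec\|\chi g\|^2+\D_\chi+\mu^2M+C_\La(\mu^2+e^{-2s})+(\La^{-1}+C_\La h)\F.
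\end{equation}

Suppose that $h$ decays exponentially. By \eqref{conf} with $\La$ fixed and large, $e^{cs}\F\to0$ for some $c\in(0,1)$. On the other hand, $e^{3s/2}\F\to\infty$. Let $s_k'$ maximize $e^{3s/2}\F$ over $s\le k$, and let $s_k$ maximize $e^{cs}\F$ over $s\ge s_k'$. Then $s_k\to\infty$ and
\begin{equation}\label{env}
\F(s_k+\sigma)\le\F(s_k)\max(e^{-c\sigma},e^{-3\sigma/2}).
\end{equation}
We now let $\La=\La_k\to\infty$ so slowly that $C_\La(M^{-1}+h+e^{-s})\to0$. We divide all quadratic quantities by $\F(s_k)$ and work on bounded intervals of $\sigma$.

Let $I=\int\chi(\Ga-1)\mathfrak e$ and $\mathfrak p=\int\chi\Om a\Phi_x$. These two quantities and $\D_\chi$ are $O(\F)$. By \eqref{cons} and \eqref{Fco},
\[
I'=-\mathfrak p+o(1),\qquad \mathfrak p'+\mathfrak p=-\D_\chi+o(1).
\]
We also have $\Phi_x^2\le\mathfrak e+\frac12(\Phi_x^2-\sin^2\Phi)$ and $\int\chi\Om^2|\Phi_x^2-\sin^2\Phi|\lec e^{-\La}\F$. As $\Om^2\sim2(\Ga-1)$ on the support of $\chi$, the Cauchy-Schwarz inequality gives $\mathfrak p^2\le(2I+o(1))\D_\chi$.

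Along a subsequence, $I$ thus converges in $C^1_{loc}$ to a nonnegative function $I_\infty\in C^{1,1}_{loc}$ such that
\[
I_\infty''+I_\infty'\ge\frac{(I_\infty')^2}{2I_\infty}\qquad\text{where }I_\infty>0.
\]
This says that $\sqrt{I_\infty}$ is a convex function of $\tau=e^{-\sigma}\in(0,\infty)$. By \eqref{env}, it is bounded by $C\max(\tau^{c/2},\tau^{3/4})$. Hence it vanishes identically. It follows that $\D_\chi\to0$ in $L^1_{loc}$. Since $I\gtrsim\mu^2M-o(1)$, we also have $\mu^2M\to0$ locally uniformly.

Next, we repeat \eqref{HJ} for $\cP_\chi=\langle\chi\Om a,\G(\chi\Theta)\rangle$. This gives
\[
|\cP_\chi|+\big|\cP_\chi'+\cP_\chi+\|\chi\Theta\|_{-1}^2\big|\lec\sqrt{\D_\chi\F}.
\]
So $\|\chi\Theta\|_{-1}\to0$ in $L^2_{loc}$. Applying \eqref{coer} to $\chi g$, we get $\|\chi g\|\to0$ in $L^2_{loc}$. The right-hand side of \eqref{conf} therefore tends to $0$ in $L^1_{loc}$, while $\cC_\La=\F+o(1)$. Integrating over $-T\le\sigma\le0$ and using \eqref{env}, we obtain $1\le e^{-2T}e^{3T/2}$. This is a contradiction.
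\end{proof}

\subsection{The moment of inertia and the sharp rate}

\begin{prop}\label{rate}
As $s\to\infty$, one has $M=\sqrt s+1+o(1)$.
\end{prop}

\begin{proof}
\emph{Step 1: an identity.} Let $\Psi=\max(\Phi-(n-1)\pi,0)$ and $p=\sin\Psi$. Define
\[
J=\int\Om^2(1+\cos\Psi)\,dx,\qquad \mathfrak c=\int(1+\cos\Psi)\,a^2dx.
\]
Then $J'=-\langle\Om p,a\rangle$ and $\|\Om p\|_2^2\le2J$, so $|J'|\lec\sqrt{Jh}$. Multiplying the equation by $p$ gives
\begin{equation}\label{Jid}
J''+J'=\int\cos\Psi\,(\Psi_x-\sin\Psi)^2dx+\|a\|_2^2-\mathfrak c+\int p\,\V_\Phi\,dx.
\end{equation}
We evaluate $J$ and the right-hand side, writing $z=e^x$.

For $z\le\sqrt\mu$, the outer kink contributes $8\mu^2z^2/(\mu^2+z^2)$ to the integrand of $J$. For $z\ge\sqrt\mu$, the corrected kink is $\pi-2\mu(z^{-1}-z)$, which contributes $8\mu^2$ because $\Om=2z/(1-z^2)$. In both regions the relative error is $O(\mu)$. The terms linear in $g_1$ are $O(\mu\|g_1\|)$ by \eqref{g2}. The tails of the inner kinks contribute $O(\mu^3+\rho)$. Thus
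\begin{equation}\label{B}
J=8\mu^2M+O(\mu\vt+\mathfrak r).
\end{equation}

On $\{\Psi>0\}$, the inner tails have $L^2$ norm $O(\sqrt\rho+\|g_1\|)$. Up to these tails and to higher-order terms,
\[
\Psi_x-\sin\Psi=2\mu z(1-\cos K_1)+(\p_x-\cos K_1)g_1
\]
on this set. To the right of the kink, the expression is $4\mu z+(\p_x+1)g_1$, and $\cos\Psi$ is close to $-1$. The cross term vanishes to leading order, since $\int z(\p_x+1)g_1\,dx=0$. The last term in \eqref{Jid} is $O(\omega+\|g\|^4)$. Hence
\begin{equation}\label{C}
J''+J'=-8\mu^2+\|a\|_2^2-\mathfrak c+O(\mathfrak r).
\end{equation}

\emph{Step 2: the leading order.} Both $J$ and $J'$ tend to $0$. By \eqref{A} and \eqref{C}, the integrals $Y=\int_s^\infty8\mu^2$ and $Y_1=\int_s^\infty2h$ are finite, and
\begin{equation}\label{YY}
J+J'=(1+o(1))Y+O(h),\qquad Y_1=(1+o(1))Y+O(h).
\end{equation}
Let $l_1=-\frac12\log Y_1$, so that $l_1'=h/Y_1$. Fix a large $T$, and then $\kappa\ll1/T$. By Proposition \ref{noexp}, there are arbitrarily large $s$ with $l_1'(s)\le\kappa$.

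For such $s$, the monotonicity of $h$ gives $Y_1\simeq Y_1(s)$ and $h\lec\kappa Y_1$ on $[s,s+T]$. By \eqref{YY} and \eqref{B}, $\mu^2M\simeq J\simeq Y_1$ there, so $\mu^2\simeq Y_1/l_1$. Integrating \eqref{A} over this interval, we get
\[
h(s+T)\lec\frac{Y_1(s)}{l_1(s)}+\frac{h(s)}T,\qquad\text{and so}\qquad l_1'(s+T)\le\tfrac12l_1'(s)+\frac C{l_1(s)}.
\]
This can be iterated, and $l_1'\lec1/l_1$ for all large $s$. Consequently $h\simeq\mu^2$ and $M\lec\sqrt s$. By \eqref{chain}, $\omega$ then decays exponentially.

Now $J\sim8\mu^2M$ and $J'=o(J)$, so $\mu(s+\sigma)\sim\mu(s)$ for bounded $\sigma$. We average \eqref{A} over $[s-T,s]$ and over $[s,s+T]$, use the monotonicity of $h$, and let $T\to\infty$. This gives $h\sim4\mu^2$. By \eqref{YY}, $l_1'\sim1/(2l_1)$. Altogether,
\begin{equation}\label{lead}
h\sim4\mu^2,\qquad J\sim Y\sim8\mu^2M,\qquad M\sim\sqrt s,\qquad \int_s^\infty\|a\|_2^2\sim4\mu^2.
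\end{equation}
The last relation uses \eqref{s3} and $\int_s^\infty(\omega+\mu^{5/2})=o(\mu^2)$.

\emph{Step 3: the errors are of lower order.} We write
\[
a=\beta\,\frac{\Om p}{\|\Om p\|_2}+a^\perp,\qquad \langle a^\perp,\Om p\rangle=0.
\]
Then
\[
\beta^2\ge\frac{(J')^2}{2J}\ge-\frac{J'}{\sqrt s}-\frac J{2s}.
\]
By \eqref{lead}, the integral of the right-hand side over $[s,\infty)$ is $(8-4+o(1))\mu^2$. This exhausts $\int_s^\infty\|a\|_2^2$, so
\begin{equation}\label{perp}
\int_s^\infty\|a^\perp\|_2^2=o(\mu^2).
\end{equation}
The region $x\le x_1+C$ contributes only $O_C(\mu^2)$ to $J$ and to $\|\Om p\|_2^2$. Outside it, $1+\cos\Psi\lec e^{-2C}+o(1)$. Therefore
\[
\|\Om p\|_2^2\sim2J,\qquad \mathfrak c\lec\|a^\perp\|_2^2+o(\beta^2).
\]
Moreover, $\|p-K_1'\|\lec\mu$, and $K_1'$ is the zero mode of $-\p_x^2+\cos2K_1$. Thus $\|(-\p_x^2+\W_{\Phi\Phi})p\|_{-1}\lec\mu$. We also have $\Om|p|\lec\mu+\Om|g_1|$. Inserting the splitting of $a$ into \eqref{HJ} and using \eqref{g2}, we find
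\begin{gather*}
|\cP|\lec\vt\big(\|a^\perp\|_2+M^{-1/2}\|a\|_2\big),\\
|\cP'+\cP+\vt^2|\lec\|a\|_2\big(\|a^\perp\|_2+M^{-1/2}\|a\|_2+\sqrt\omega+\mu^2\big).
\end{gather*}
As $h(s-1)-h(s)=o(\mu^2)$, there is a time in $[s-1,s]$ at which $\|a\|_2=o(\mu)$, and hence $\cP=o(\mu^2)$. Integrating from that time and using \eqref{perp}, we conclude that
\begin{equation}\label{small}
\int_s^\infty(\mathfrak r+\mathfrak c)=o(\mu^2).
\end{equation}

\emph{Step 4: the constant.} Integrating \eqref{C} now gives $J+J'=Y-4\mu^2+o(\mu^2)$. Since $Y'=-8\mu^2$, this reads
\[
(J-Y)'+(J-Y)=(4+o(1))\mu^2.
\]
Hence $J-Y\sim4\mu^2$, and \eqref{B} gives
\[
Y=-Y'\big(M-\tfrac12+o(1)+O(\vt/\mu)\big).
\]
By \eqref{small}, the averages of $\vt/\mu$ over unit intervals tend to $0$. Let $l=-\frac12\log Y$. By \eqref{lead}, $M=l+\frac12\log(8l)+o(1)$ and $l'\simeq s^{-1/2}$. Therefore
\[
l'\big(2l+\log(8l)-1\big)=1+s^{-1/2}\big(o(1)+O(\vt/\mu)\big).
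\]
Integration gives $l^2+l\log(8l)-2l=s+o(\sqrt s)$. Taking square roots,
\[
\sqrt s=l+\tfrac12\log(8l)-1+o(1)=M-1+o(1).\qedhere
\]
\end{proof}

\subsection{The radiation and the conclusion of the argument}
We return to $n\ge0$. Proposition \ref{rate}, the relation $\la_1\sim2e^s\mu$, and \eqref{chain} give
\begin{equation}\label{final}
\la_j(s)\sim\la_j^*(e^s),\qquad1\le j\le n.
\end{equation}
It remains to pass to slices of constant $t$, and from $\Phi$ to $u$.

First, we treat the interior. Since $H$ is bounded,
\[
|\phi|\lec|x|^{1/2}\lec\Big(\frac{t-r}{t+r}\Big)^{1/4}\qquad\text{for }\eta\ge1.
\]
On the cone $t-r=A$, interpolation with Proposition \ref{out} gives $r|\p_+\Phi|\lec(A/r)^{1/8}$. The energy flux $\int(\frac r2(\p_+\Phi)^2+\W/r)\,dr$ through the part $r\ge CA$ of this cone is thus $O(C^{-1/4})$. The point $r=CA$ of the cone has a value of $\eta$ that depends only on $C$. By Proposition \ref{count}, the energy crossing the piece of hyperboloid that joins this point to the axis tends to $2n$ as $A\to\infty$. Hence
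\[
\limsup_{A\to\infty}\ \limsup_{t\to\infty}\ \big(\text{energy in }\{r\le t-A\}\text{ at time }t\big)\le2n.
\]
Let $A(t)\to\infty$ slowly. By Proposition \ref{stat}, on $r\le t-A(t)$ the pair $(\Phi,\Phi_t)$ is a sum of $n$ increasing bubbles, up to $o(1)$ in $\mathcal E$. By \eqref{locconv} and \eqref{final}, their scales can be taken to be $\la_j^*(t)$.

Secondly, we treat the wave zone. By \eqref{transp}, $\p_-(\sqrt r\,\Phi)(t,t-q)$ converges as $t\to\infty$, locally uniformly in $q$. By Proposition \ref{out}, $\sqrt r\,\p_+\Phi\to0$. So, locally uniformly in $q$,
\[
\sqrt r\,(\Phi_t,\Phi_r)(t,t-q)\to(\gamma(q),-\gamma(q)).
\]
The function $\gamma$ vanishes for $q\le1$, and it belongs to $L^2(\R)$ by conservation of energy.

We now use the existence of radiation fields \cite[Theorem 2.1]{DKM}, for radial waves on $\R^{4+1}$. It states that every $\gamma\in L^2(\R)$ comes from a unique radial finite-energy solution $v$ of $\Box v=0$, in the sense that as $t\to\infty$
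\[
r^{3/2}(v_t,v_r)-(\gamma,-\gamma)(t-r)\to0\quad\text{and}\quad r^{1/2}v\to0\qquad\text{in }L^2(dr).
\]
We put $u_L=rv$, which is a free wave. Its norm on $r\le t-A(t)$ tends to $0$. If $A(t)$ grows slowly enough, the norm of $(\phi-u_L,\phi_t-\p_tu_L)$ on $r\ge t-A(t)$ also tends to $0$, and so does that of the tails of the bubbles. This proves \eqref{res} with $\Phi$ in place of $u$.

Finally, the definition of $\Phi$ gives
\[
|u|\le|\Phi|,\qquad Bu_t=\Phi_t,\qquad Bru_r=r\Phi_r+\int_0^u(B-B^{-1})\,dv.
\]
Fix $r_0\ge1$. On $r\le r_0$, the norm of $(u,u_t)$ and the quartic energy are bounded in terms of the norm of $(\Phi,\Phi_t)$, which tends to $0$ there. On $r\ge r_0$, the norm of $(u-\Phi,u_t-\Phi_t)$ and the quartic energy are $O(r_0^{-2})$. Letting $r_0\to\infty$ proves \eqref{res} and the decay of the quartic energy. The energy identity follows, because the bubbles and $u_L$ are asymptotically orthogonal. Theorem \ref{main} is proved. \qed

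\end{document}
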